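\documentclass[a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
{\theorembodyfont{\rmfamily}\newtheorem{Rem}[Thm]{Remark}}
\def\pf{\noindent{\it Proof.}\hskip 8pt}
\def\qed{\hspace*{\fill}$\Box$\vskip 10pt}
\def\C{{\mathbb C}}\def\R{{\mathbb R}}
\def\cB{{\mathcal B}}\def\cD{{\mathcal D}}\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}\def\cG{{\mathcal G}}\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}\def\cL{{\mathcal L}}\def\cN{{\mathcal N}}
\def\cQ{{\mathcal Q}}\def\cR{{\mathcal R}}\def\sS{{\mathsf S}}
\def\tN{{\widetilde N}}\def\eps{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\trace}{trace}

\begin{document}
\title{The Riemann hypothesis for the Ruelle zeta function\\ of a negatively curved surface}
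\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract}:
{\small We prove a converse to Selberg's theorem on the zeta function of a hyperbolic surface. Let $\zeta_R$ be the Ruelle zeta function of a closed surface of negative curvature. If all but finitely many zeros of $\zeta_R$ in the right half plane lie on some vertical line, then the curvature is constant. The same is true if the zeros are merely symmetric about a vertical line, as a functional equation would require, or if they approach a line at the rate $O(1/|s|)$. No pinching is assumed, and the length spectrum may have arbitrary multiplicities. For the proof we construct a damped wave operator on the surface which annihilates all horocyclic plane waves. We show that its high eigenvalues are exactly the zeros of $\zeta_R$, and compare its traces at positive and at negative times.}

\section{Introduction}

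In 1956 A.~Selberg found that the closed geodesics of a compact hyperbolic surface define an Euler product which obeys a functional equation and, up to finitely many exceptions, the Riemann hypothesis (see \cite{Se56}). S.~Smale proposed to study such products for general hyperbolic flows (see \cite{Sm67}), and D.~Ruelle brought the transfer operators of statistical mechanics to bear on them (see \cite{Ru76}). By this method the meromorphic continuation has been established for all smooth Anosov flows (see \cite{GLP13}, \cite{DyZw16}). The zeros and poles are eigenvalues of the generator of the flow. This generator is far from normal, so that nothing forces them onto a line.

J.~Hilgert and D.~Mayer asked in \cite{HiMa02} whether a Riemann hypothesis can nevertheless hold for dynamical zeta functions beyond those of Selberg and Artin--Weil. For the Kac--Baker spin chain they identified the spectrum of the Ruelle operator with that of a second, symmetric operator, and drew from this some evidence for a positive answer. In this paper we decide the question for the geodesic flows on closed surfaces of negative curvature, the most direct generalization of Selberg's setting.

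What is known about the zeros in variable curvature is asymptotic. F.~Faure and M.~Tsujii showed that the spectrum of a contact Anosov flow lies in vertical bands, and that in an isolated first band most of it concentrates near a line (see \cite{FaTs24}, and also \cite{CeGu21}). For the differently weighted semiclassical zeta function all high zeros of the first band approach a line (see \cite{FaTs17}). T.~Humbert combined the concentration with Katok's entropy rigidity to prove that a strictly $\frac19$-pinched surface with the length spectrum of a hyperbolic surface is hyperbolic (see \cite{Hu26}). These results leave open whether the zeros can lie exactly on the line near which they concentrate.

We show that for the Ruelle zeta function this happens only in constant curvature. More precisely, by Theorem \ref{MAIN} the Riemann hypothesis with respect to any vertical line, and the symmetry of the zeros under any reflection $s\mapsto 2a-s$, are each equivalent to constancy of the curvature.

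As in \cite{HiMa02}, the proof passes from the transfer operator to a second operator with the same spectrum. Ours is a damped wave operator on the surface, the damping being the geodesic curvature of the horocycles. It can be run backwards in time, which the transfer operator cannot. At positive times a closed geodesic contributes to its trace with weight about $1$, and at negative times with the inverse of its expansion factor. If the zeros are symmetric about $\Re s=a$, the comparison shows that $2a$ is the topological entropy. Counting zeros shows that $2a$ is at most the Liouville entropy, and Katok's theorem \cite{Ka82} applies.

In constant curvature the passage between the two operators is the Poisson transform (see \cite{DFG15}, \cite{GHW18}). A realization of the first band by waves on the base manifold in variable curvature is the subject of the recent preprint \cite{EW26}; our construction does not depend on it. Its essential feature is the accuracy. There are about $T$ zeros per unit length at height $T$, while a closed geodesic contributes only $O(1)$, so that errors of order $1/T$ matter. We borrow the invariance of resonant states along horocycles from \cite{FaGu18} and the use of a Green's form from \cite{LeZa01}. The counting argument is that of \cite{Sj00}, and its combination with Katok's theorem that of \cite{Hu26}. Trace formulas were used to find eigenvalues of damped operators away from the line of concentration in \cite{An10}.

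The paper is arranged as follows. Section \ref{TO} collects the facts on the geodesic flow and its transfer operator. In Section \ref{PW} we construct kernels with a prescribed action on plane waves, and in Section \ref{DW} the damped wave operator. Section \ref{EQ} identifies its eigenvalues with the zeros of the zeta function. In Section \ref{TF} we count the zeros and derive the trace formula, and in Section \ref{RH} we prove the main theorem.

\section{The transfer operator of the geodesic flow}\label{TO}

Let $N=\Gamma\backslash\tN$ be a closed connected oriented $C^\infty$ surface with curvature $K\le-\kappa^2$, $\kappa>0$. We normalize the Ruelle zeta function as
\[
\zeta_R(s)=\prod_\gamma\left(1-e^{-s\ell_\gamma}\right),
\]
where $\gamma$ runs over the oriented primitive closed geodesics and $\ell_\gamma$ is the length. The zeros with $\Re s>0$ will be called {\it nontrivial}. They are always counted with multiplicity and are symmetric under complex conjugation.

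On the unit tangent bundle $\pi\colon SN\to N$, with fibers $S_x$, let $\phi_\tau$ be the geodesic flow, $X$ its generator, $V$ the generator of the rotations of the fibers, and $X^\perp=[V,X]$. Fix $o\in\tN$ and an open ball $\cB$ about $o$ containing the closure of a fundamental domain. For $\xi$ in the ideal boundary $\partial\tN$ let $b_\xi$ be the Busemann function with $b_\xi(o)=0$ which decreases towards $\xi$. We identify $(x,\xi)$ with the unit vector $\nabla b_\xi(x)$, give $\partial\tN$ the angle coordinate of $S_o$, and write the angle measure of $S_x$ as $j(x,\xi)\,d\xi$. For $w=(x,\xi)$ put
\[
b_w=b_\xi-b_\xi(x),\qquad U(w)=\Delta b_\xi(x),\qquad J_\tau(w)=\exp\int_0^\tau U(\phi_{-t}w)\,dt,
\]
where $\Delta=\dv\nabla$. The curvature $U$ of the horocycles satisfies $U\ge\kappa$ and $XU+U^2+K=0$, and $Y=X^\perp+UV$ spans the unstable bundle. The fields $X$ and $Y$ are tangent to the leaves $\tN\times\{\xi\}$, where they are $\nabla b_\xi$ and its rotation $\nabla^\perp b_\xi$. The {\it plane waves} $e_\xi=e^{-sb_\xi}$ satisfy
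\begin{equation}\label{plane}
(s^2-\Delta)e_\xi=sU(\cdot,\xi)\,e_\xi .
\end{equation}
For a closed geodesic, $J_\gamma=\exp\int_\gamma U$ is the expanding eigenvalue of the Poincar\'e map; it does not depend on the orientation. We write $h$ for the topological entropy and $h_L$ for the entropy of the Liouville measure. By Pesin's formula $h_L$ is the mean value of $U$. By \cite{HuKa90}, $U\in C^\alpha(SN)$ for every $\alpha<2$.

\begin{Lemma}\label{REG}
\begin{enumerate}
\item[{\rm(i)}] For all $n$ and $r$ the map $S_x\ni w\mapsto b_w\in C^n(B(x,r))$ is of class $C^{7/4}$, uniformly in $x$. The identifications $S_x\cong\partial\tN$ are $C^{7/4}$ diffeomorphisms, and $\nabla\log j(\cdot,\xi)$ is smooth with uniformly bounded derivatives.
\item[{\rm(ii)}] For $p\in C^1$ one has $j^{-1}X(jp)=(X-U)p$ and $j^{-1}Y(jp)=\dv(pY)$.
\item[{\rm(iii)}] Let $\beta_w$ be the derivative of $b_w$ with respect to $w\in S_x$. Then $(b_w,\beta_w)\colon\tN\to\R^2$ is a diffeomorphism, $\nabla\beta_w\perp\nabla b_w$, and $|\nabla\beta_w|=j(\cdot,\xi)/j(x,\xi)$.
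\end{enumerate}
\end{Lemma}

\pf
(i) The map $(\tau,r,w)\mapsto(\pi\phi_\tau e^{rY}w,w)$ is a $C^{15/8}$ diffeomorphism onto $\tN\times S\tN$, and the first component of its inverse is $b_w(y)$. Hence the second differences of $w\mapsto b_w$ with step $u$ are $O(|u|^{15/8})$ in $C^0(B(x,r))$. They are bounded in every $C^m(B(x,r))$, because the unstable leaves are uniformly smooth. By interpolation they are $O(|u|^{7/4})$ in $C^n$. The rest follows, since the identification $S_x\to S_y$ is $w\mapsto\nabla b_w(y)$, its inverse has the same form, and its derivative has modulus $|\nabla\beta_w(y)|$.

(ii) The Liouville measure is $j\,dx\,d\xi$ and is preserved by $X$. On $\tN$ the fields $\nabla b_\xi$ and $\nabla^\perp b_\xi$ have divergence $U$ and $0$.

(iii) Differentiating $|\nabla b_w|=1$ gives the orthogonality. So $\beta_w$ is constant on the geodesics issuing from $\xi$ and strictly monotone across them. Its range contains a neighborhood of $0$ independent of $w$. By (ii) we have $Xj=-Uj$, whence $\beta_w=J_\tau(w)\beta_{\phi_{-\tau}w}$. Thus the range is $\R$.
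\qed

We shall use the lemma mostly in the following form. If $w,w'\in S_x$ differ by the angle $u\in[-\pi,\pi]$, then on $B(x,r)$
\begin{equation}\label{phase}
b_w-b_{w'}=u\Phi,\qquad \|\Phi\|_{C^n}\le C,\qquad|\nabla\Phi|\ge C^{-1},\qquad\Phi=\beta_{w'}+O(|u|^{1/2}).
\end{equation}

The transfer operator is the push forward $(\phi_\tau)_*$ on complex vector fields $Z$ in the span of $X^\perp$ and $V$. Let $\cL=[X,\cdot\,]$, so that for large $\Re s$
\[
\widehat Z(s):=(\cL+s)^{-1}Z=\int_0^\infty e^{-s\tau}(\phi_\tau)_*Z\,d\tau .
\]
Contraction with the differential of the contact form identifies these fields with the $1$-forms which annihilate $X$. The flow has no resonances with positive real part on functions or on $2$-forms annihilating $X$. Therefore \cite{DyZw16} gives the following (see \cite[\S\S2.3, 3.1]{DyZw17}).

\begin{Prop}\label{DZ}
The function $\zeta_R$ is meromorphic on $\C$ and holomorphic for $\Re s>0$. The resolvent $(\cL+s)^{-1}$ continues meromorphically as an operator from smooth fields to distributions. Its polar part at $\rho$ is a finite sum $\sum_{i\ge1}(s-\rho)^{-i}(-\cL-\rho)^{i-1}\Pi_\rho$. For $\Re\rho>0$ the order of $\zeta_R$ at $\rho$ is the rank of $\Pi_\rho$.
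\qed
\end{Prop}

Write $Z=pY+qV$ and $\widehat Z=\hat pY+\hat qV$. The coefficients of $\widehat Z$ in the smooth frame $X^\perp,V$ are $\hat p$ and $U\hat p+\hat q$. By Lemma \ref{REG} the gradient along the leaves gives a $\Gamma$-invariant operator
\begin{equation}\label{nablas}
\nabla_sp:=j^{-1}e^{-sb_\xi}\nabla\big(p\,j\,e^{sb_\xi}\big)=(X+s-U)p\;\nabla b_\xi+\dv(pY)\,\nabla^\perp b_\xi .
\end{equation}
It removes the poles of $\hat p$ in the right half plane.

\begin{Lemma}\label{THETA}
The map $Z\mapsto\nabla_s\hat p(s)$ continues to a holomorphic family of bounded operators $\Theta_s\colon C^1\to C^0$ on $\Re s>0$.
\end{Lemma}

\pf
From $[X,Y]=-UY$ and $[X,V]=UV-Y$ we get $(X+s-U)\hat p=p+\hat q$ and $(X+s+U)\hat q=q$. Hence the components of $\nabla_s\hat p$ are $p+\hat q$ and $\dv\widehat Z-V\hat q$, where
\begin{equation}\label{qhat}
\hat q=\int_0^\infty e^{-s\tau}J_\tau^{-1}\,q\circ\phi_{-\tau}\,d\tau,\qquad
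\dv\widehat Z=\int_0^\infty e^{-s\tau}(\dv Z)\circ\phi_{-\tau}\,d\tau .
\end{equation}
As the flow preserves volume, $\|d\phi_{-\tau}\|\le CJ_\tau$. Together with $\int_0^\tau J_t\,dt\le J_\tau/\kappa$ this gives $\|J_\tau^{-1}q\circ\phi_{-\tau}\|_{C^1}\le C\|q\|_{C^1}$. So for $\Re s>0$ the first integral converges in $C^1$ and the second in $C^0$.
\qed

\section{Plane waves and kernels with given symbol}\label{PW}

Fix $\eps=10^{-3}$ and a constant $\sigma_1$ which is large in terms of $N$. In particular, the integral defining $\widehat Z$ is to converge in $C^1$ for $\Re s\ge\sigma_1$. From now on $T$ is a large parameter and $s$ lies in the closure of
\[
\Omega_T=\{s=\sigma+it:\ 0<\sigma<2\sigma_1,\ |t-T|<T^\eps\}.
\]
Constants do not depend on $T$ or $s$. Let $\omega\in C_c^\infty\big((-\frac12,\frac12);[0,1]\big)$ be even and equal to $1$ near $0$.

By a {\it kernel} we mean a $\Gamma$-invariant function $k(x,y)$ on $\tN\times\tN$, measurable in $x$ and smooth in $y$, for which all the norms
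\[
\|k\|_n=\sup_x\sum_{g\in\Gamma}e^{(\sigma+\kappa/4)d(x,go)}\sum_{i\le n}T^{-i}\|\nabla_y^ik(x,\cdot)\|_{L^2(g\cB)}
\]
are finite. We also use
\[
\|k\|_*=\sup_x\int_{\tN}|k(x,y)|\,e^{(\sigma+\kappa/4)d(x,y)}dy\le C\|k\|_0 .
\]
A kernel maps distributions on $N$ to bounded functions, and its transpose maps $L^1(N)$ to $C^\infty(N)$. With $\Lambda=\sqrt{-\Delta}$ on $N$, the Hilbert--Schmidt norm of $k(1+\Lambda/T)^2$ is at most $C\|k\|_2$. A kernel also acts on plane waves, by $ke_\xi=\sS_k(\cdot,\xi)e_\xi$. We call
\[
\sS_k(w)=\int_{\tN}k(\pi w,y)\,e^{-sb_w(y)}dy
\]
its {\it symbol}. The aim of this section is to realize a given symbol exactly.

For functions on a circle $S_x$ put
\[
\|F\|_T=\|F\|_\infty+T^{-1}\|F'\|_\infty+T^{-3/2}[F']_{1/2},
\]
where $[\,\cdot\,]_{1/2}$ is the H\"older seminorm. By interpolation the middle term is controlled by the other two. Let $\omega_L$ multiply the $m$-th Fourier coefficient by $\omega(m/LT)$. An approximate solution of our problem is
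\[
m_L^{s'}F(y)=\frac{T}{2\pi L\int\omega}\int_{S_x}F(w)\,e^{s'b_w(y)}\,\omega\Big(\frac{b_w(y)}L\Big)\,\omega\Big(\frac{\beta_w(y)}L\Big)\,|\nabla\beta_w(y)|\,dw .
\]
This function is supported in a ball about $x$ whose radius depends only on $L$ and is $O(L)$ for $L\le1$.

\begin{Lemma}\label{LOCAL}
Let $T^{-1/20}\le L\le L_0$, and let $s'\in\{s,iT\}$ satisfy $L|s-s'|\le1$. Put $\cN F(w)=\int m_L^{s'}F\,e^{-sb_w}dy$. Then, with constants depending on $L_0$,
\begin{gather*}
T^{-n}\|\nabla^nm_L^{s'}F\|_{L^2}\le C_n(T/L)^{1/2}\|F\|_\infty,\\
\|\cN F-\omega_LF\|_T\le C\big(T^{-1/28}+L|s-s'|\big)\|F\|_\infty .
\end{gather*}
\end{Lemma}

\pf
Suppose $f$ is supported in the ball just mentioned and $\nabla^if=O(L^{-i})$ for all $i$. By (\ref{phase}) and integration by parts,
\begin{equation}\label{ibp}
\Big|\int f\,e^{-it(b_w-b_{w'})}dy\Big|\le C_ML^2(1+LT|u|)^{-M}\qquad\mbox{for all }M,
\end{equation}
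and the same holds with $T$ in place of $t$. Expand $\|m_L^{s'}F\|_{L^2}^2$ as an integral over $w,w'$ and apply (\ref{ibp}). The result is at most $C(T/L)^2L^2(LT)^{-1}\|F\|^2_\infty$. Each derivative costs a factor $T$, and the first estimate follows.

In the coordinates $(b,\beta)$ belonging to $w'$, the integral kernel of $\cN$ is
\[
\cN(w,w')=\frac{T}{2\pi L\int\omega}\iint\omega(b/L)\,e^{(s'-s)b}\,\omega(\beta/L)\,e^{-su\Phi}\,db\,d\beta .
\]
Let $\cN_0$ be obtained by replacing $su\Phi$ with $iTu\beta$. Up to $O(T^{-\infty})$ it is the kernel of $c\,\omega_L$, with a constant $c=1+O(L|s-s'|)$. For $|u|\ge T^{-9/10}$ both kernels are $O(T^{-\infty})$ by (\ref{ibp}). For smaller $u$ we have $|su\Phi-iTu\beta|\le CT^{-7/20}$. Hence
\[
\|\cN F-c\,\omega_LF\|_\infty\le CT^{1-9/10-7/20}\|F\|_\infty=CT^{-1/4}\|F\|_\infty .
\]
A second difference in $w$ with step $|u'|\le1/T$ multiplies the amplitude by
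\[
e^{-s(b_{w+u'}-b_w)}+e^{-s(b_{w-u'}-b_w)}-2,
\]
which is $O(|Tu'|^{7/4})$ in every $C^n$ by Lemma \ref{REG}. So (\ref{ibp}) gives $\|\cN F\|_{C^{7/4}}\le CT^{7/4}\|F\|_\infty$. The same bound holds for $\omega_LF$. Interpolation between $C^0$ and $C^{7/4}$ now gives the second estimate.
\qed

The frequencies which $\omega_L$ misses become low frequencies when seen from a point farther out. Iterating this observation gives an exact solution.

\begin{Prop}\label{EXACT}
Let $T$ be large. To every measurable $F$ on $SN$ with $\|F\|_T:=\sup_x\|F|_{S_x}\|_T<\infty$ one can assign a kernel $k_F$, linearly in $F$ and holomorphically in $s\in\Omega_T$, such that
\[
\sS_{k_F}=F,\qquad\|k_F\|_n\le C_nT^{1/2}\|F\|_T .
\]
\end{Prop}

\pf
We work first on $S_o=\partial\tN$. Say that a function $m$ on $\tN$ represents $F$ if $F(\xi)=\int m\,e_\xi\,dy$. In this case $m\circ g^{-1}$ represents
\[
\varpi(g)F(\xi)=e^{-sb_\xi(go)}F(g^{-1}\xi).
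\]
The weight $W(g)=e^{(\sigma+\kappa/4)d(o,go)}$ is submultiplicative and bounds the norm of $\varpi(g)$ on $L^\infty$.

Cover the circle of radius $R$ about $o$ by open arcs of length $1$, with multiplicity at most $3$. Let $I_i\subset\partial\tN$ be their radial projections, $\chi_i$ a subordinate partition of unity, and $g_io$ an orbit point within the diameter of $N$ of the $i$-th arc. The usual shadow and bounded distortion estimates give, with constants independent of $R$,
\begin{gather*}
\sum_i|I_i|\le C,\qquad|I_i|\le Ce^{-\kappa R},\\
|b_\xi(g_io)+R|\le C\ \mbox{ on }I_i,\qquad|g_i'|\le C|I_i|\ \mbox{ on }g_i^{-1}I_i .
\end{gather*}
Take $s'=s$ in Lemma \ref{LOCAL} and put $F^\sharp=F-\omega_LF$. Then
\begin{equation}\label{step}
F=\cN F+F_0+\sum_i\varpi(g_i)F_i,
\end{equation}
where $F_0=\omega_LF-\cN F$ and $F_i=\big(e^{sb_{\,\cdot}(g_io)}\chi_iF^\sharp\big)\circ g_i$. The product and chain rules give
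\[
\|F_i\|_T\le Ce^{-\sigma R}|I_i|^{3/2}\|F^\sharp\|_T+C_R\big(\|F^\sharp\|_\infty+T^{-1}\|(F^\sharp)'\|_\infty\big).
\]
For $L\ge1$ we have $\|F^\sharp\|_T\le C\|F\|_T$, and the last bracket is at most $CL^{-1/2}\|F\|_T$. Therefore
\[
\|F_0\|_T+\sum_iW(g_i)\|F_i\|_T\le\big(Ce^{-\kappa R/4}+C_RL^{-1/2}+C_LT^{-1/28}\big)\|F\|_T .
\]
We choose $R$, then $L$, then $T$ so large that the factor on the right is at most $\frac12$.

In (\ref{step}) the term $\cN F$ is represented by $m^s_LF$. Apply (\ref{step}) again to $F_0$ and to the $F_i$, and so on. This represents $F$ by a series $M_sF$ of translates of functions of the form $m_L^s(\cdot)$. The terms are holomorphic in $s$, and by Lemma \ref{LOCAL} the series converges geometrically, with
\[
\sum_gW(g)\,T^{-n}\|\nabla^nM_sF\|_{L^2(g\cB)}\le C_nT^{1/2}\|F\|_T .
\]

For $F$ on $SN$ and $x$ in the fundamental domain put $k_F(x,\cdot)=M_s\big(F(x,\cdot)e^{-sb_{\,\cdot}(x)}\big)$, and extend by invariance. Multiplication by $e^{-sb_{\,\cdot}(x)}$ and the identification $S_x\cong S_o$ are bounded for $\|\cdot\|_T$, and the claim follows.
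\qed

\section{The damped wave operator}\label{DW}

By (\ref{plane}) we need an operator whose symbol is $U$. We obtain its main part by quantizing a smooth approximation of $U$.

Put $\delta=\frac12-\eps$. Let $S_\delta$ be the class of symbols whose derivatives of order $m$ are $O(T^{\delta m})$. Let $\Psi$ be the corresponding algebra of compactly microlocalized pseudodifferential operators on $N$, with semiclassical parameter $1/T$ (see \cite{Zw12}). Their Schwartz kernels are smooth, and $O(T^{-\infty})$ off the diagonal. We lift them to kernels on $\tN$ with the same properties, supported at bounded distance from the diagonal.

Mollifying $U$ in charts at the scale $T^{-\delta}$ with an even mollifier gives smooth functions $U_T$ with
\[
\|U-U_T\|_\infty\le CT^{-1+3\eps},\qquad\|U_T\|_{C^{3/2}}\le C,\qquad\|U_T\|_{C^m}\le C_mT^{\delta(m-2+\eps)}\quad(m\ge2).
\]
Identify vectors with covectors and define
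\[
a_T(x,\eta)=\big(U_T(x,-\eta/|\eta|)-\kappa\big)\,\omega(|\eta|-1),\qquad A=\kappa+\Op(a_T),\qquad\cG=i\Lambda+\tfrac12A .
\]
Then
\[
\cD_0(s):=(s+i\Lambda-\tfrac12A)(s-\cG)=s^2-\Delta-sA+B,\qquad B=\tfrac14A^2-\tfrac i2[\Lambda,A].
\]
Since the first derivatives of $a_T$ lie in $S_\delta$, the operator $B$ belongs to $\C+\Psi$. By (\ref{plane}),
\[
\cD_0(s)e_\xi=s\,r_s\,e_\xi,\qquad r_s=U-\sS_{A-B/s},
\]
where a constant is its own symbol.

\begin{Lemma}\label{WKB}
\begin{enumerate}
\item[{\rm(i)}] $\|r_{iT}\|_\infty\le CT^{-1+3\eps}$, $\ \|r_s-r_{iT}\|_\infty\le CT^{-5/4}$, and $\|r_s|_{S_x}\|_{C^{3/2}}\le C$.
\item[{\rm(ii)}] There are $n$ and $r$ such that for all smooth $\chi$ on $\tN$
\[
\big|[A-B/s,\chi]\,e_\xi(x)\big|\le CT^{-1}\|\nabla\chi\|_{C^n(B(x,r))}\,|e_\xi(x)| .
\]
\end{enumerate}
\end{Lemma}

\pf
In a chart the full symbol of $A-B/s$ is $c=\kappa+a_T+a'$, where $a'\in T^{\eps-1}S_\delta$ varies with $s$ only by an element of $T^{\eps-2}S_\delta$. Put $z=s-iT$, and let $Q$ be the difference between $b_w$ and its linear part at $x$. As $\delta<\frac12$, we have the standard expansion (see \cite[\S18]{Sh01})
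\[
(A-B/s)(fe^{-sb_w})(x)\sim\sum_\alpha\frac{T^{-|\alpha|}}{\alpha!}\,\partial_\eta^\alpha c(x,-w)\,D_y^\alpha\big(fe^{-zb_w-iTQ}\big)\big|_{y=x}.
\]
Every term is a product of $T^{m-|\alpha|}z^l\,\partial^\alpha_\eta c\;\partial^{\alpha'}f(x)$ and a polynomial in the derivatives of $b_w$, with $2m+l+|\alpha'|\le|\alpha|$. Call the terms coming from $\kappa+a_T$ with $|\alpha|\le1$ principal. The others are $O(T^{\eps-1})$, and $O(T^{2\eps-3/2})$ if $l+|\alpha'|\ge1$.

For (i) take $f=1$. The principal term with $\alpha=0$ is $U_T(w)$. Those with $|\alpha|=1$ add up to a multiple of the radial derivative of $a_T$, which vanishes at $|\eta|=1$. This gives the first two bounds. Taking the $C^{3/2}$ norm in $w$ of a nonprincipal term costs at most a factor $T^{3\delta/2}$, by Lemma \ref{REG}, so that these norms are bounded. The remainder of the expansion is as small as we like in $C^0$ and bounded by a fixed power of $T$ in $C^{7/4}$. It is therefore negligible in $C^{3/2}$.

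For (ii) take $f=\chi-\chi(x)$. Only terms with $|\alpha'|\ge1$ survive, and the principal ones are $O(T^{-1})$.
\qed

We remove the error $r_s$ in two steps. Most of it is removed by a kernel of very short range, and only the rest by Proposition \ref{EXACT}.

\begin{Prop}\label{OPER}
Let $c_0=1/200$. For large $T$ there is a kernel $E(s)=E_0+E_1(s)$, holomorphic in $s\in\Omega_T$, such that
\[
\cD(s):=\cD_0(s)-sE(s)
\]
annihilates every plane wave $e_\xi$. The kernel $E_0$ does not depend on $s$, and
\[
\|E_0\|_n\le C_nT^{-2/5},\qquad\|E_0\|_*\le CT^{-1/2-c_0},\qquad\|E_1(s)\|_n\le C_nT^{-1/2-c_0}.
\]
\end{Prop}

\pf
Put $L=T^{-1/40}$ and $E_0(x,\cdot)=m_L^{iT}(r_{iT}|_{S_x})$. By Lemmas \ref{LOCAL} and \ref{WKB}, $\|E_0\|_n\le C_nL^{-1/2}T^{-1/2+3\eps}$. The support of $E_0(x,\cdot)$ has area $O(L^2)$, so that $\|E_0\|_*\le CL^{1/2}T^{-1/2+3\eps}$. The same lemmas show that
\[
F:=r_s-\sS_{E_0}=(r_s-r_{iT})+(r_{iT}-\omega_Lr_{iT})+(\omega_Lr_{iT}-\cN r_{iT})
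\]
satisfies
\[
\|F\|_T\le C\big(T^{-5/4}+(LT)^{-3/2}+(T^{-1/28}+LT^\eps)T^{-1+3\eps}\big)\le CT^{-1-c_0}.
\]
Take $E_1(s)=k_F$.
\qed

The operator $S(s)=(s+i\Lambda-\frac12A)^{-1}$ has norm $O(1/T)$ on $L^2(N)$, and
\begin{equation}\label{first}
S(s)\cD(s)=s-\cG-\cE(s),\qquad\cE(s)=sS(s)E(s),\qquad\|\cE(s)\|_{HS}\le CT^{-2/5}.
\end{equation}
By G\aa rding's inequality,
\begin{equation}\label{range}
\tfrac12\kappa-o(1)\le\Re\cG\le\tfrac12\max U+o(1).
\end{equation}
Thus $\cD(s)\colon H^2(N)\to L^2(N)$ is a holomorphic Fredholm family which is invertible for $\sigma\le\kappa/4$ and for $\sigma\ge\sigma_1$. The points $\rho$ where it is not invertible are its {\it eigenvalues}. The multiplicity of $\rho$ is the dimension of
\[
\cQ_\rho={\mathcal O}_\rho(L^2)\big/\cD\,{\mathcal O}_\rho(H^2),
\]
where ${\mathcal O}_\rho$ denotes germs of holomorphic functions. It equals the order of vanishing of the Fredholm determinants used below (see \cite{GoSi71}). By elliptic regularity one may replace $L^2,H^2$ by $H^{-3},H^{-1}$ in this definition.

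\section{The equality of the two spectra}\label{EQ}

Write $\cD(s)=c(s)-\Delta-sk$ with a scalar $c(s)$ and a kernel $k$, and let $\cD(s)^{\sf t}$ be the transpose. Let $v\in C^\infty(N)$, lifted to $\tN$. For a continuous vector field $f$ on $\tN$ with
\[
|f|_\xi:=\sum_g\sup_{g\cB}|fe_\xi|<\infty
\]
we define the Green's form
\[
\cJ_\xi(f)=\int\langle f,e_\xi\nabla v-v\nabla e_\xi\rangle\,dx-s\iint v(x)k(x,y)e_\xi(y)\Big(\int_{[x,y]}f\Big)dy\,dx .
\]
The innermost integral is the line integral along the geodesic segment. The double integral converges absolutely, since for any kernel
\begin{equation}\label{segment}
\iint\Big|v(x)k(x,y)e_\xi(y)\int_{[x,y]}f\Big|\,dy\,dx\le C\|v\|_{L^1(N)}\|k\|_*\,|f|_\xi .
\end{equation}
Indeed, $|e_\xi(y)|\le e^{\sigma d(x,y)}|e_\xi|$ on the segment, and at most $C(1+d(x,y))$ of its $\Gamma$-translates meet a given ball $g\cB$. Because $\cD(s)e_\xi=0$, we have for $\varphi\in C^1_c(\tN)$
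\begin{equation}\label{green}
\int(\cD(s)^{\sf t}v)\,\varphi\,e_\xi\,dx=\int v\,[\cD(s),\varphi]e_\xi\,dx=\cJ_\xi(\nabla\varphi).
\end{equation}

The functional $\Theta\mapsto\int\cJ_\xi(\Theta\,j\,e^{sb_\xi})\,d\xi$ is defined on compactly supported continuous fields $\Theta$ tangent to the leaves of $S\tN$. It is $\Gamma$-invariant, so it descends by periodization to a bounded functional $\cJ$ on the continuous leafwise fields of $SN$. Define
\[
\langle\cF_sZ,v\rangle=\cJ(\Theta_sZ).
\]
The right side is bounded in terms of $\|Z\|_{C^1}\|v\|_{C^1}$. So $\cF_s\colon C^1\to H^{-3}(N)$ is a holomorphic family on $\Omega_T$. Let $\pi_*$ be integration over the fibers.

\begin{Lemma}\label{INTER}
For smooth $Z$ one has $\cD(s)\pi_*\hat p(s)=\cF_sZ$ on $\Omega_T$. The distribution $\pi_*\hat p(s)$ is holomorphic at $\rho\in\Omega_T$ if and only if $\Pi_\rho Z=0$.
\end{Lemma}

\pf
Put $\varphi=p\,j\,e^{sb_\xi}$ in (\ref{green}), integrate over $\xi$ and periodize. This gives $\langle\cD(s)\pi_*p,v\rangle=\cJ(\nabla_sp)$ for all $p\in C^1(SN)$. For $\sigma>\sigma_1$ it applies to $\hat p(s)$, and the identity follows by analytic continuation.

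If $\Pi_\rho Z=0$, then $\widehat Z$ is holomorphic at $\rho$ by Proposition \ref{DZ}. For the converse let $F\in C^{3/2}(SN)$. We repeat the above computation with the kernel $k_F$ of Proposition \ref{EXACT} in place of $\cD(s)$ and with $v=1$. It gives
\[
\int_{SN}F\hat p=\langle\pi_*\hat p,\,k_F^{\sf t}1\rangle-\cJ'(\Theta_sZ),
\]
where the functional $\cJ'$ is bounded by (\ref{segment}) and holomorphic in $s$. The function $k_F^{\sf t}1$ is smooth. So if $\pi_*\hat p$ is holomorphic at $\rho$, the continuation of the left side is holomorphic there too. Apply this to smooth $F$ and to $FU$. Since $\hat q$ is holomorphic, both coefficients $\hat p$ and $U\hat p+\hat q$ of $\widehat Z$ are holomorphic at $\rho$.
\qed

It remains to see that $\cD$ has no spurious eigenvalues.

\begin{Lemma}\label{ONTO}
Let $T$ be large and $s\in\Omega_T$. If $\cD(s)^{\sf t}v=0$ and $\langle\cF_sZ,v\rangle=0$ for all smooth $Z$, then $v=0$.
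\end{Lemma}

\pf
Suppose that $\|v\|_{L^2}=1$. Then $\sigma>\kappa/4$, the function $v$ is smooth, and
\begin{equation}\label{quasi}
\|(\Delta+t^2)v\|_{L^2}\le CT .
\end{equation}
We show that $v$ is locally almost orthogonal to all plane waves, and that this is impossible.

{\it Step 1.} For $\psi\in C_c^\infty(\cB)$ let $\chi$ be the primitive of $\psi$ along the geodesics issuing from $\xi$ which vanishes near $\xi$. It is supported in the region $\Sigma_\xi$ swept out by $\cB$ under the forward gradient flow of $b_\xi$. Use the coordinates $(b,\beta)$ of $w=(o,\xi)$, in which $j\,dx=db\,d\beta$. Within bounded distance of $\Sigma_\xi$ we have $b\ge-C$, $j\le C$ and $|\beta|\le C$. Hence the sum of $\sup j|e_\xi|$ over the balls $g\cB$ near $\Sigma_\xi$ is bounded. For large $b$ the function $\chi$ depends only on $\beta$. So by Lemma \ref{REG} its derivatives of order $n\ge1$ are $O(\|\psi\|_{C^n}\,j)$, and in particular $|\nabla\chi|_\xi\le C\|\psi\|_{C^1}$.

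By density the hypothesis holds for all $Z$ of class $C^1$. Take for $Z$ the periodization of $pY$, where $p=\psi_0(x)\mu(\xi)e_\xi(x)$ with $\psi_0\in C_c^\infty(\cB)$ and $\mu\in C^1(\partial\tN)$. On $S\tN$ we then have $\hat q=0$ and $\hat p\,j\,e^{sb_\xi}=\mu(\xi)\chi$, where $\chi$ belongs to $\psi=\psi_0\,j(\cdot,\xi)$. Thus
\[
0=\langle\cF_sZ,v\rangle=\int\mu(\xi)\,\cJ_\xi(\nabla\chi)\,d\xi .
\]
To justify the unfolding, truncate the second integral in (\ref{qhat}); the truncations converge uniformly on $SN$, and on the cover in the norms $|\cdot|_\xi$. Now $\mu$ is arbitrary, $\psi_0$ may run through a countable dense set, and $j(\cdot,\xi)$ is smooth and positive. So for almost every $\xi$ and all $\psi$,
\[
0=\cJ_\xi(\nabla\chi)=\int v\,(2s\psi-\Delta\chi)\,e_\xi\,dx-s\int v\,[A-B/s+E,\chi]\,e_\xi\,dx .
\]
Divide by $s$. The term with $\Delta\chi$ becomes $O(T^{-1})$, and so does the commutator with $A-B/s$, by Lemma \ref{WKB}. The commutator with $E$ contributes $O(T^{-1/2-c_0})$, by (\ref{segment}) and Proposition \ref{OPER}. For some $n$ and almost every $\xi$ we therefore have
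\begin{equation}\label{small}
\Big|\int v\,\psi\,e^{-sb_\xi}dx\Big|\le CT^{-1/2-c_0}\|\psi\|_{C^n}\qquad\mbox{for all }\psi\in C_c^\infty(\cB).
\end{equation}

{\it Step 2.} Let $c(y,\xi,\lambda)$ be supported in $y\in\cB$ and uniformly smooth in $y$. For $T/4\le\lambda\le4T$ put
\[
\cR_cf(\xi,\lambda)=T^{1/2}\int c\,f(y)\,e^{-i\lambda b_\xi(y)}dy .
\]
The gradient of $\lambda b_\xi-\lambda'b_{\xi'}$ has size comparable to $|\lambda-\lambda'|+T|\xi-\xi'|$, and the same quantity bounds its higher derivatives. So the integral kernel of $\cR_c\cR_c^*$ is $O\big(T(1+|\lambda-\lambda'|+T|\xi-\xi'|)^{-3}\big)$. By Schur's test $\cR_c$ is bounded from $L^2$ to $L^2(d\xi\,d\lambda)$, uniformly in $T$. Integration by parts gives
\[
(t^2-\lambda^2)\cR_cv=\cR_c(\Delta+t^2)v+\lambda\cR_{c'}v
\]
with another amplitude $c'$ of the same kind. By (\ref{quasi}), $(\lambda-t)\cR_cv$ is bounded in $L^2$. On any bounded range of $\lambda-t$, on the other hand, $\cR_cv=O(T^{-c_0})$ by (\ref{small}). Hence, for some $n$,
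\begin{equation}\label{Rsmall}
\|\cR_cv\|_{L^2}=o(1)\,\sup_{\xi,\lambda}\|c\|_{C^n}\qquad(T\to\infty).
\end{equation}

{\it Step 3.} Let $\psi$ be supported in a small disc in $\cB$ with normal coordinates. Let $\omega_1\in C_c^\infty((\frac12,2))$ equal $1$ on $[\frac34,\frac43]$. By (\ref{quasi}) and ellipticity,
\[
\|\psi v\|^2=(2\pi)^{-2}\iiint\omega_1(|\eta|/T)\,e^{i\eta\cdot(y-y')}\,\overline{\psi v(y)}\,\psi v(y')\,d\eta\,dy\,dy'+o(1).
\]
Write $b_\xi(y)-b_\xi(y')=\theta(y,y',\xi)\cdot(y-y')$ by Taylor's formula. As the disc is small, $\xi\mapsto\theta$ is $C^1$-close to the parametrization $\xi\mapsto db_\xi(y)$ of the unit covectors. So we may substitute $\eta=\lambda\theta(y,y',\xi)$, and the Jacobian is smooth in $(y,y')$. The phase becomes $\lambda(b_\xi(y)-b_\xi(y'))$, and the amplitude is $T$ times a function which is uniformly smooth in $(y,y')$. Expand this function in a Fourier series in $(y,y')$ and apply the Cauchy--Schwarz inequality and (\ref{Rsmall}) to each term. We get $\|\psi v\|=o(1)$. Finitely many such discs cover a fundamental domain, and this contradicts $\|v\|=1$.
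\qed

We can now compare the two operators.

\begin{Thm}\label{SPEC}
For large $T$ the zeros of $\zeta_R$ in $\Omega_T$ are exactly the eigenvalues of $\cD$, with the same multiplicities. In particular only finitely many nontrivial zeros have real part at most $\kappa/4$.
\end{Thm}

\pf
For $\rho\in\Omega_T$ let $\Xi Z$ be the class of $s\mapsto\cF_sZ$ in $\cQ_\rho$. It vanishes if and only if $\cD(s)^{-1}\cF_sZ=\pi_*\hat p(s)$ is holomorphic at $\rho$. By Lemma \ref{INTER} and Proposition \ref{DZ}, the rank of $\Xi$ is therefore the order of $\zeta_R$ at $\rho$.

We claim that $\Xi$ is onto. Lemma \ref{INTER} gives $\cF_s\cL Z+s\cF_sZ=\cD(s)\pi_*p$, so the image of $\Xi$ is invariant under multiplication by $s$. By Lemma \ref{ONTO} this image projects onto $\cQ_\rho/(s-\rho)\cQ_\rho$, which is the cokernel of $\cD(\rho)$. As $s-\rho$ is nilpotent on $\cQ_\rho$, the claim follows.
\qed

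\section{The trace formula}\label{TF}

For $\psi\in C_c^\infty(\R)$ put
\[
\hat\psi_T(s)=\int\psi(\tau)e^{\tau(s-iT)}d\tau,\qquad W_\psi=\int\psi(\tau)e^{\tau(\cG-iT)}d\tau .
\]
In vertical strips $\hat\psi_T$ decays faster than any power of $|\Im s-T|$. From now on $\gamma$ runs over all oriented closed geodesics, primitive or not. With $\ell_\gamma^\sharp$ the primitive length, put $c_\gamma=\ell_\gamma^\sharp/(1-J_\gamma^{-1})$ and
\[
P_T(\psi)=\sum_\gamma c_\gamma\Big(\psi(\ell_\gamma)e^{-iT\ell_\gamma}+J_\gamma^{-1}\psi(-\ell_\gamma)e^{iT\ell_\gamma}\Big).
\]

\begin{Lemma}\label{DG}
If $0\notin\operatorname{supp}\psi$, the Schwartz kernel of $W_\psi$ is $O(T^{1/2})$ and $\trace W_\psi=P_T(\psi)+o(1)$. If $\psi$ is supported near $0$, then $\trace W_\psi=T\operatorname{area}(N)\psi(0)+o(T)$.
\end{Lemma}

\pf
This is the formula of \cite{DuGu75} with an amplitude in $S_\delta$. Write $e^{\tau\cG}=B_\tau e^{i\tau\Lambda}$, so that $\partial_\tau B_\tau=\frac12B_\tau e^{i\tau\Lambda}Ae^{-i\tau\Lambda}$. By Egorov's theorem this equation can be solved in $\C+\Psi$, with symbols of class $S_\delta$ also in $\tau$. The principal symbol of $B_\tau$ is the exponential of the integral of $\frac12(\kappa+a_T)$ along the flow from $0$ to $\tau$. On a closed geodesic and for $\tau=\pm\ell_\gamma$ it equals $J_\gamma^{\pm1/2}+o(1)$. Integration by parts in $\tau$ shows that we may insert the factor $\omega(\Lambda/T-1)$ on the right of $W_\psi$, up to a smoothing error $O(T^{-\infty})$.

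Let $\pm\tau>0$ on the support of $\psi$. There are no conjugate points, so the Schwartz kernel of $e^{i\tau\Lambda}\omega(\Lambda/T-1)$ is, up to $O(T^{-\infty})$, a finite sum over $g\in\Gamma$ of terms
\[
T^{3/2}\int e^{iT\lambda(\tau\mp d(x,gy))}c_g(\tau,x,y,\lambda)\,d\lambda
\]
with classical amplitudes, supported where $d(x,gy)$ is bounded away from $0$. Applying $B_\tau$ multiplies the amplitudes by its principal symbol, up to $T^{2\delta-1}S_\delta$. The method of stationary phase applies to amplitudes in $S_\delta$, with relative error $O(T^{2\delta-1})$. In the variables $(\tau,\lambda)$ it shows that the Schwartz kernel of $W_\psi$ is $T^{1/2}\sum_g\tilde c_g(x,y)e^{\mp iTd(x,gy)}$ with $\tilde c_g\in S_\delta$. This is the pointwise bound.

The critical set of $d(x,gx)$ is the axis of $g$, and it is transversally nondegenerate. So the leading term of the trace is that for $A=0$, with the contribution of each closed geodesic multiplied by $J_\gamma^{\pm1/2}$. All Morse indices vanish, and by \cite{DuGu75} the contribution for $A=0$ is
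\[
\ell_\gamma^\sharp\,\big(J_\gamma^{1/2}-J_\gamma^{-1/2}\big)^{-1}\psi(\pm\ell_\gamma)\,e^{\mp iT\ell_\gamma}.
\]
This proves the first assertion. For the second use the parametrix for short times. The stationary point is at $\tau=0$, where $B_0=1$, so the leading term is the usual Weyl term.
\qed

To transfer this formula to the zeros of $\zeta_R$ we need bounds on their number.

\begin{Prop}\label{COUNT}
There are $O(T)$ nontrivial zeros with $|\Im\rho-T|\le1$. For every $\eta>0$ only $o(T)$ of them satisfy $\Re\rho\ge\frac12h_L+\eta$.
\end{Prop}

\pf
We use the following consequence of Jensen's formula. Let $\cK(s)$ be a holomorphic family of operators on a rectangle of fixed size, with $\|\cK\|^2_{HS}\le n$ everywhere and $\|\cK\|\le\frac12$ at a given point. Then $\det_2(1-\cK)$ has $O(n)$ zeros in a given compact subset, because $\log|\det_2(1-\cK)|$ is at most $n$ everywhere and at least $-n$ at that point.

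For real $\mu$ consider the normal operator
\[
\cG_\mu=i\Lambda+\tfrac12\kappa+(\mu-\tfrac12\kappa)\,\omega(\Lambda/T-1).
\]
Then $\cG-\cG_\mu\in\Psi$. By Theorem \ref{SPEC} and (\ref{first}), the zeros of $\zeta_R$ in $\Omega_T$ with $\Re s>\mu$ are those of $\det_2(1-\cK)$, where
\begin{equation}\label{Kdef}
\cK(s)=(\cG-\cG_\mu+\cE(s))(s-\cG_\mu)^{-1}.
\end{equation}
As $\sigma_1$ is large, $\|\cK\|\le\frac12$ for $\sigma=\sigma_1$. The operator $\Lambda$ has $O(1+\lambda)$ eigenvalues in $[\lambda,\lambda+1]$. Hence $\|\cK\|_{HS}^2\le CT$ if $\sigma-\mu$ is bounded below by a positive constant. The choice $\mu=0$ gives the first claim.

For the second take $\mu=\frac12h_L$ and $0<\nu<1$. Choose a smooth $U_1$ with $\|U-U_1\|_\infty\le\nu$. A time average of $U_1$ has the form $U_1-Xf$ with $f$ smooth, and is bounded by $\max U+1$. By ergodicity we can arrange that $\|U_1-Xf-h_L\|_{L^2}\le C\nu$. Conjugate $\cG+\cE$ by the exponential of $\Op\big(\pm\frac12f(x,-\eta/|\eta|)\,\omega(|\eta|-1)\big)$. For the appropriate sign this replaces $\cG-\cG_\mu$ by an operator $B'\in\Psi$ with principal symbol $\frac12(U_T-Xf-h_L)\,\omega(|\eta|-1)$. It replaces $\cE$ by an operator whose Hilbert--Schmidt norm is still $o(1)$.

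For large $T$ the norm of $B'$ is bounded independently of $\nu$. Exchanging $U_T$ for $U_1$ changes $B'$ by $O(\nu)+o(1)$ in norm. So the local Weyl law gives, for the normalized eigenfunctions $\varphi_i$ of $\Lambda$ and bounded $\lambda-T$,
\[
\sum_{\lambda_i\in[\lambda,\lambda+1]}\|B'\varphi_i\|^2\le C\nu^2T+o(T).
\]
The new family (\ref{Kdef}) therefore satisfies $\|\cK\|_{HS}^2\le C_\eta\nu^2T+o(T)$ for $\sigma\ge\mu+\eta/2$, and $\|\cK\|\le\frac12$ for $\sigma=\sigma_1$. Since $\nu$ is arbitrary, the claim follows.
\qed

\begin{Prop}\label{TRACE}
Let $\rho$ run over the nontrivial zeros of $\zeta_R$. As $T\to\infty$,
\[
\sum_\rho\hat\psi_T(\rho)=
\begin{cases}
P_T(\psi)+o(1)&\mbox{if }0\notin\operatorname{supp}\psi,\\
T\operatorname{area}(N)\psi(0)+o(T)&\mbox{if $\psi$ is supported near }0 .
\end{cases}
\]
\end{Prop}

\pf
By Lidskii's theorem $\trace W_\psi$ is the sum of $\hat\psi_T$ over the eigenvalues of $\cG$. These eigenvalues and the zeros $\rho$ have polynomially bounded counting functions. In both sums we may therefore discard the points with $|\Im s-T|\ge T^\eps/3$. By Theorem \ref{SPEC},
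\[
\sum_\rho\hat\psi_T(\rho)-\trace W_\psi=\frac1{2\pi i}\oint\hat\psi_T\,\frac{D'}{D}\,ds+O(T^{-\infty}),
\]
where $D(s)=\det\big(1-\cE(s)(s-\cG)^{-1}\big)$. The contour is a rectangle with vertical sides on $\sigma=\kappa/4$ and $\sigma=\sigma_1$, and with horizontal sides near $t=T\pm T^\eps/2$.

The function $D$ is the quotient of the determinants $\det(1-\cK)$ formed from (\ref{Kdef}), for $\mu=0$, with and without $\cE$. In both cases $\cK$ has trace norm $O(T^2)$, and norm at most $\frac12$ for $\sigma=\sigma_1$. By Jensen's formula and the Borel--Carath\'eodory inequality we can choose the horizontal sides so that $D'/D$ is bounded on them by a power of $T$. They then contribute $O(T^{-\infty})$.

On the vertical sides $(s-\cG)^{-1}$ is bounded, by (\ref{range}). The resolvent identity gives
\[
\|(1+\Lambda/T)^{-2}(s-\cG)^{-1}\|_{HS}\le CT^{1/2},\qquad\|(1+\Lambda/T)^{-2}S\|_{HS}\le C .
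\]
From $2s=S^{-1}+(s-\cG)+A$ we get
\[
2s\,(s-\cG)^{-1}S=(s-\cG)^{-1}+S+(s-\cG)^{-1}AS .
\]
With (\ref{first}) and the bounds of Proposition \ref{OPER} it follows that on these sides
\begin{align*}
\log D(s)&=-\trace\big(E(s)\,s\,(s-\cG)^{-1}S\big)+O(T^{-4/5})\\
&=-\tfrac12\trace\big(E_0(s-\cG)^{-1}\big)+O(T^{-c_0}).
\end{align*}
Integrate by parts, and extend the integral of the main term to the full vertical lines. Laplace inversion, which (\ref{range}) permits, gives
\[
\sum_\rho\hat\psi_T(\rho)-\trace W_\psi=\tfrac12\trace(E_0W_{\tau\psi})+O(T^{-c_0}).
\]
The trace on the right is always $O(T^{-2/5}T^{1/2})=o(T)$. If $0\notin\operatorname{supp}\psi$, the pointwise bound of Lemma \ref{DG} shows that it is at most $CT^{1/2}\|E_0\|_*\le CT^{-c_0}$. The proposition now follows from Lemma \ref{DG}.
\qed

\section{The Riemann hypothesis for the Ruelle zeta function}\label{RH}

We come to the main result.

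\begin{Thm}\label{MAIN}
For a closed connected oriented surface of negative curvature the following statements are equivalent.
\begin{enumerate}
\item[{\rm(i)}] The curvature is constant.
\item[{\rm(ii)}] For some $a\in\R$, all but finitely many nontrivial zeros of $\zeta_R$ lie on the line $\Re s=a$.
\item[{\rm(iii)}] For some $a\in\R$, the nontrivial zeros with their multiplicities are invariant under $s\mapsto2a-s$, up to finitely many exceptions.
\item[{\rm(iv)}] For some $a\in\R$, the nontrivial zeros satisfy $\Re\rho=a+O(1/|\rho|)$.
\end{enumerate}
In this case $a=h/2$.
\end{Thm}

\pf
In constant curvature $\zeta_R(s)=Z_S(s)/Z_S(s+h)$ with the Selberg zeta function $Z_S$. So (i) implies (ii) with $a=h/2$, by \cite{Se56}. Clearly (ii) implies (iv). It also implies (iii), because the zeros are invariant under conjugation. Now assume (iii) or (iv).

We show first that $2a=h$. Fix $\psi_0\in C_c^\infty((-1,2);[0,1])$ with $\psi_0=1$ on $[0,1]$. For $x\ge2$ put
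\[
\psi(\tau)=e^{-a\tau}\psi_0(\tau-x),\qquad\psi^*(\tau)=e^{-2a\tau}\psi(-\tau).
\]
Then $\widehat{\psi^*}_T(s)$ is the complex conjugate of $\hat\psi_T(2a-\bar s)$. Proposition \ref{TRACE}, applied to $\psi$ and to $\psi^*$, gives for fixed $x$ and $T\to\infty$
\begin{multline}\label{compare}
\sum_\rho\big(\hat\psi_T(\rho)-\hat\psi_T(2a-\bar\rho)\big)\\
=\sum_\gamma c_\gamma\,\psi_0(\ell_\gamma-x)\big(e^{-a\ell_\gamma}-J_\gamma^{-1}e^{a\ell_\gamma}\big)e^{-iT\ell_\gamma}+o(1).
\end{multline}
Under (iii) the left side tends to $0$. Under (iv) all but finitely many zeros satisfy $x|\Re\rho-a|\le1$, and the term belonging to such a zero is
\[
2\int\psi_0(\tau-x)\sinh\big(\tau(\Re\rho-a)\big)e^{i\tau(\Im\rho-T)}d\tau=O\Big(\frac{x}{|\rho|\,(1+|\Im\rho-T|)^3}\Big).
\]
By Proposition \ref{COUNT} the left side of (\ref{compare}) is then at most $Cx+o(1)$, with $C$ independent of $x$.

The sum on the right of (\ref{compare}) is finite. It is thus almost periodic in $T$ and returns arbitrarily close to its value at $T=0$. In both cases we conclude that
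\begin{equation}\label{balance}
\Big|\sum_\gamma c_\gamma\psi_0(\ell_\gamma-x)e^{-a\ell_\gamma}-\sum_\gamma c_\gamma\psi_0(\ell_\gamma-x)J_\gamma^{-1}e^{a\ell_\gamma}\Big|\le Cx .
\end{equation}
The number of closed geodesics with length in $[x,x+1]$ has exponential growth rate $h$. The sum of $J_\gamma^{-1}$ over these geodesics has as growth rate the pressure of $-U$, which is $0$ (see \cite{BoRu75}, \cite{PaPo90}). The weights $c_\gamma$ lie between $C^{-1}$ and $Cx$. So the two sums in (\ref{balance}) have the growth rates $h-a$ and $a$. If these were different, the larger would exceed $h/2>0$, and (\ref{balance}) would fail for large $x$. Hence $2a=h$.

Next we show that $2a\le h_L$. Suppose not. By Proposition \ref{COUNT} only $o(T)$ zeros with $|\Im\rho-T|\le1$ have real part at least $\frac12(a+\frac12h_L)$. Under (iv) these are all the zeros at this height, and under (iii) at least half of them. So there are $o(T)$ such zeros altogether, which contradicts the second case of Proposition \ref{TRACE}.

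Thus $h\le h_L$, and by the variational principle the two entropies agree. By Katok's theorem \cite{Ka82} this happens for a closed surface of negative curvature only if the curvature is constant.
\qed

\begin{Rem}
The theorem applies as well to Smale's form of the zeta function, normalized as $Z_S(s)=\prod_{k\ge0}\zeta_R(s+kh)$. In the right half plane it has the same zeros as $\zeta_R$, and apart from $s=h$ they lie in the strip $0<\Re s<h$. So in nonconstant curvature $Z_S$ violates the Riemann hypothesis. Nor does it satisfy any functional equation $Z_S(h-s)=G(s)Z_S(s)$ in which $G$ has only real zeros and poles.
\end{Rem}

\begin{Rem}
Two questions remain open. We have not excluded that in variable curvature the nontrivial zeros are distributed, without any symmetry, over several vertical lines. Furthermore, the proof of Proposition \ref{TRACE} uses that $N$ is a surface. In dimension $n$ there are about $T^{n-1}$ eigenvalues per unit length, and the regularity of the horospheres no longer suffices for our estimate of $E_1$. We expect that the Riemann hypothesis then characterizes the locally symmetric spaces.
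\end{Rem}

\end{document}
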